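\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbb X}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\Sg}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\tU}{\widetilde U}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title[The $\phi^{1/2}$ correction to the LSW theory]{The $\phi^{1/2}$ correction to the Lifshitz--Slyozov--Wagner theory of Ostwald ripening}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the three-dimensional Mullins--Sekerka flow starting from many well separated balls with independent radii. When the volume fraction $\phi$ tends to $0$, the radii follow the Lifshitz--Slyozov--Wagner law. Several formal theories, which do not agree, predict a correction of order $\phi^{1/2}$. We prove that this correction exists on every bounded time interval and we compute it. It differs from the one of Marqusee and Ross.
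\end{abstract}

\section{Introduction}

Let $N$ and $L$ be two large numbers and $\mathbb T=(\R/L\mathbb Z)^3$. Given $x_1,\dots,x_M\in\mathbb T$ and positive numbers $v_1^0,\dots,v_M^0$, we consider the droplets
$$
B\Big(x_i,\frac{(v_i^0)^{1/3}}{N}\Big),\qquad i=1,\dots,M .
$$
We let their boundary $\Gamma(t)$ move according to the Mullins--Sekerka problem
\begin{equation}\label{MS}
\left\{
\begin{array}{rcll}
\Delta U&=&0&\text{on }\mathbb T\setminus\Gamma(t),\\
U&=&\kappa/N&\text{on }\Gamma(t),\\
\mathcal V&=&N^{-2}[\partial_nU]&\text{on }\Gamma(t).
\end{array}\right.
\end{equation}
Here $\kappa$ is the mean of the principal curvatures, $\mathcal V$ is the outward normal velocity, and the jump is taken as outside minus inside. The powers of $N$ only fix the units of $U$ and $t$. A droplet which shrinks to a point is removed. There will be about $N$ droplets per unit volume. Hence $1/N$ is, to leading order, a fixed multiple of $\phi^{1/2}$, where $\phi$ is the volume fraction, and the screening length is of order one.

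In the theory of Lifshitz, Slyozov and Wagner (LSW) \cite{LS,W}, all droplets are balls and feel the same field. Fix $T>0$ and let $\X$ be the space of bounded Borel functions on $[0,T]$, with the sup norm $\|\cdot\|$. For $a\in\X$, we denote by $V(t;a,v)$ the solution to
\begin{equation}\label{ode}
\dot V=3\big(a(t)V^{1/3}-1\big),\qquad V(0)=v,
\end{equation}
extended by $0$ after it vanishes. If the initial volumes have the probability density $f_0$, we set
$$
n[a]=\int\one_{V>0}f_0\dd v,\qquad \rho[a]=\int V^{1/3}f_0\dd v,\qquad J[a]=a\rho[a]-n[a].
$$
The LSW field $u$ is determined by the conservation of volume, $J[u]=0$. For compactly supported $f_0$, this equation has a unique locally bounded solution on $[0,\infty)$ \cite{NP}.

\medskip

The LSW law is derived in \cite{N,NO,NV} for models in which the droplets are forced to remain balls, with error estimates in \cite{GN}. Deformations and motion of the centres are taken into account in \cite{AF,AFK}. These works concern the limit $\phi\to0$. The effect of a small positive $\phi$ is a long-standing question. Marqusee and Ross \cite{MR} obtained a correction of order $\phi^{1/2}$ by multiplying the growth rate of a droplet by $1+\text{radius}/\text{screening length}$. Tokuyama and Kawasaki \cite{TK} and Marder \cite{Mar} argued that the evolution creates correlations which contribute at the same order. H\"onig, Niethammer and Otto \cite{HNO1} recovered the theories of \cite{MR} and \cite{Mar} from different closure assumptions, and Niethammer and Vel\'azquez \cite{NV8} formally derived a model with screening-induced fluctuations. The rigorous analysis of \cite{HNO2} identifies the scaling $\phi^{1/2}$ for the rate of change of the energy at one instant, in the monopole approximation. To our knowledge, no expansion of the size distribution to order $\phi^{1/2}$ has been proved at a positive time, even in that approximation. We prove one for the full problem \eqref{MS}.

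\medskip

We work under the following assumptions, in which $C_0$ and $f_0$ are fixed:
\begin{itemize}
\item the centres are deterministic and separated:
\begin{equation}\tag{H1}\label{H1}
|x_i-x_j|\ge4\ell\quad\text{for }i\ne j,\qquad \ell=(C_0N^{1/3})^{-1};
\end{equation}
\item the system is large, $N^{1/2}\le L\le\exp(N^{1/200})$, and if $\mathbb T$ is cut into cubes $Q$ of side $s=L/\lceil LN^{1/8}\rceil$, the number $n_Q$ of centres in each cube satisfies
\begin{equation}\tag{H2}\label{H2}
\Big|\frac{n_Q}{Ns^3}-1\Big|\le C_0N^{-1/16};
\end{equation}
\item the $v_i^0$ are independent, with a density $f_0$ supported in $[0,R_0^3]$, and
\begin{equation}\tag{H3}\label{H3}
r\mapsto f_0(r^3)\text{ belongs to }C^2([0,\infty)).
\end{equation}
\end{itemize}
Perturbed lattices satisfy \eqref{H1}--\eqref{H2}, and random centres with these properties are covered by conditioning. The classical self-similar LSW profile satisfies \eqref{H3}.

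At time $t$, we describe the boundary of droplet $i$ as the image of the unit sphere $\mathbb S$ by
\begin{equation}\label{param}
\omega\mapsto x_i+\frac1N\big(\xi_i+R_iX_{g_i}(\omega)\big),\qquad X_g=r_g\,\omega,\quad r_g=(1+3g)^{1/3},
\end{equation}
where $g_i$ is orthogonal to the spherical harmonics of degree $0$ and $1$. Its volume is $4\pi v_i/(3N^3)$ with $v_i=R_i^3$. We set $v_i=0$ after extinction. By a \emph{solution} we mean a family \eqref{param}, with $g_i$ small in $H^3(\mathbb S)$, which satisfies \eqref{MS} and has the following regularity. Between extinction times, $\xi_i$ and $R_i$ are $C^1$, and $g_i$ belongs locally to $C_tH^3\cap L^2_tH^{9/2}\cap H^1_tH^{3/2}$. At an extinction time, the surviving droplets are continuous in $H^3$.

The correction is built from the LSW trajectories and from one operator:
$$
\bar V=V(t;u,v),\qquad\bar R=\bar V^{1/3},\qquad\bar q_v=u\bar R-\one_{\bar R>0},\qquad \M=4\pi DJ[u].
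$$
Note that $\int\bar q_vf_0\dd v=0$. We show in Section \ref{prelim} that $\M$ is the multiplication by $\lambda(t)^2:=4\pi\rho[u](t)$ plus a Volterra operator, so that $\sqrt\M$ is well defined on $\X$. We write $\bar q_j=\bar q_{v_j^0}$ and
\begin{equation}\label{ei}
e_i=-\frac1N\sum_{j\not\equiv i}\frac{e^{-|x_i-x_j|\sqrt\M}}{|x_i-x_j|}\,\bar q_j ,
\end{equation}
where the sum runs over all centres in $\R^3$ except $x_i$ and its periodic images. For $\psi\in C^2([0,\infty))$, we set
$$
\Psi_t[a]=\int\psi(V(t;a,v))f_0\dd v,\qquad z_{r,v}=e^{-r\sqrt\M}\bar q_v,
$$
and
\begin{multline}\label{nu1}
\nu^1_t(\psi)=\int\psi'(\bar V)\,DV(t;u,v)\big[u_1+\sqrt\M\,\bar q_v\big]f_0\dd v\\
+2\pi\int_0^\infty\!\!\int D^2\Psi_t[u](z_{r,v},z_{r,v})f_0\dd v\dd r .
\end{multline}
Here $D$ is the derivative with respect to the field, and $u_1\in\X$ is the function for which $\nu_t^1({\rm id})=0$ for all $t$ (see Lemma \ref{lemM}). Our two results are the following.

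\begin{thm}\label{thm1}
There exist $N_0$ and $C$, depending only on $T,C_0,f_0$, such that for $N\ge N_0$ the following holds on an event $\mathcal O$ of probability at least $1-\exp(-N^{1/200})$. Problem \eqref{MS} has a unique solution on $[0,T]$. It satisfies $|\xi_i|+\|g_i\|_{H^3}\le CN^{-2/3}$ and $v_i(t)=V(t;a_i,v_i^0)$, where
$$
\|a_i-u-e_i\|\le CN^{-11/20},\qquad\|e_i\|\le CN^{-49/100}.
$$
\end{thm}

\begin{thm}\label{thm2}
Given $\psi\in C^2([0,\infty))$, there exists $C$, depending only on $T,C_0,f_0,\psi$, such that for $N\ge N_0$ and $t\in[0,T]$,
$$
\E\left[\one_{\mathcal O}\Big|\frac1M\sum_{i=1}^M\psi(v_i(t))-\Psi_t[u]-\frac1N\,\nu^1_t(\psi)\Big|\right]\le\frac{C}{N^{1+1/25}}.
$$
\end{thm}

The first theorem describes the fluctuations of the field felt by each droplet. The second gives the size distribution of a typical realization up to $O(\phi^{1/2+1/50})$. The correction does not depend on the arrangement of the centres. The term $\sqrt\M\,\bar q_v$ is the response of the other droplets to a given one, and the last term of \eqref{nu1} comes from the variance of $e_i$. The theory of \cite{MR} corresponds to replacing $\sqrt\M$ by $\lambda$ and dropping the variance. We prove in Section \ref{final} that this changes the result, and that $\nu^1$ is not zero.

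\medskip

The method comes from the work of Mecherbet and Hillairet \cite{MH} on the Stokes equations with $N$ holes of size $1/N$. They average the solution around each hole at the scale $N^{-1/3}$, and they estimate the error by testing it against solutions of an adjoint problem which contains the Brinkman term. What remains is a discrepancy between an empirical measure and its limit. We use this duality twice. The first time, the test function is the Green function of the screened operator, and we obtain Theorem \ref{thm1}. The second time, it solves a screened problem with a centred \emph{random} source. It is then itself small, and the error becomes a product of two small quantities, which is $o(1/N)$. This step replaces the closure assumptions of the formal theories.

Other ingredients have known antecedents. Static versions of \eqref{ei} appear in \cite{FOT,HJ}. The linearization at a sphere is due to \cite{MS}, and the decomposition into centre, radius and shape follows \cite{AF}. We control increments of empirical distributions as in \cite{B}.

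\medskip

Section \ref{prelim} deals with a single droplet, and Section \ref{proofs} contains the proofs of both theorems. Section \ref{final} compares \eqref{nu1} with \cite{MR}. Layer potentials and local existence are treated in the appendix.

\medskip

We identify objects on $\mathbb T$ with periodic objects on $\R^3$. We write $g_l$ for the component of degree $l$ of a function $g$ on $\mathbb S$, $\|g\|_k^2=\sum(1+l)^{2k}\|g_l\|^2_{L^2}$ for its Sobolev norm, and $\oint g$ for its mean. We set
$$
\Phi(x)=\frac1{4\pi|x|},\qquad Y_\lambda(x)=e^{-\lambda|x|}\Phi(x),\qquad P(y)=\int_y^\infty f_0 .
$$
Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ never depend on $N$, $L$, $t$ or the centres. We always assume that $N$ is large.

\section{Preliminary results on the evolution of one droplet}\label{prelim}

\subsection{Analysis of the growth law}

The forward flow of \eqref{ode} is not smooth at extinction, but the backward flow is. In the next lemma, fields and volumes range over bounded sets.

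\begin{lemma}\label{lemW}
For $y\ge0$ there is a number $W(t;a,y)$ such that $V(t;a,v)>y$ if and only if $v>W(t;a,y)$. Moreover:
\begin{enumerate}
\item[i)] $|W(t;a,y)-W(t;a',y)|+|V(t;a,v)-V(t;a',v)|\lesssim\int_0^t|a-a'|$;
\item[ii)] if $v>W(t;a,0)$ and $\tau\le t$, then $V(\tau;a,v)\asymp v-W(t;a,0)+t-\tau$;
\item[iii)] $n$, $\rho$, $J$ and $\Psi_t$ are twice differentiable on $\X$, and their first and second derivatives are bounded and Lipschitz on bounded sets.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta$ solve $\zeta'(\theta)=3(1-a(t-\theta)\zeta^{1/3})$ with $\zeta(0)=y$. We have $\zeta'\ge3/2$ when $\zeta$ is below a fixed threshold, and $\zeta'\lesssim1$. Hence $\zeta(\theta)\asymp y+\theta$ and $\int_0^t\zeta^{-2/3}\lesssim1$. By Gronwall's lemma, $\zeta$ is unique, even for $y=0$. The number $W=\zeta(t)$ is Lipschitz in $a\in L^1(0,t)$, and it is increasing and bi-Lipschitz in $y$. The map $v\mapsto V$ is the inverse of $y\mapsto W$, extended by zero. This gives i) and ii).

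The implicit function theorem, in the norm $\sup|\zeta(\theta)|/(y+\theta)$, shows that $\zeta$ is smooth in $a\in\X$. Each derivative $D^k\zeta$ solves a linear equation with the integrable coefficient $-a\zeta^{-2/3}$. By induction the source is $O(\zeta^{1/3})$, so that $\|D^k\zeta\|\lesssim\zeta$. In particular $\|D^kW\|\lesssim W$. By \eqref{H3}, $|y^kP^{(k)}(y)|\lesssim1$ for $k\le3$. Statement iii) now follows from
\begin{gather*}
n[a]=P(W(t;a,0)),\qquad \rho[a]=\int_0^\infty P(W(t;a,r^3))\dd r,\\
\Psi_t[a]=\psi(0)+\int_0^\infty\psi'(y)P(W(t;a,y))\dd y .\qedhere
\end{gather*}
\end{proof}

All these derivatives are given by iterated time integrals, so they commute with expectations by Fubini's theorem. We write $\rho=\rho[u]$ and $w_t=W(t;u,0)$. Statement ii) implies that $w_t$ is Lipschitz in $t$ and that
\begin{equation}\label{R-2}
\int_0^T\bar R^{-2}\one_{\bar R>0}\dd t+\int\bar R^{-2}\one_{\bar R>0}f_0\dd v\lesssim1 .
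\end{equation}
Since the volume is conserved and the radii are bounded, $\rho$ is bounded below. Thus $u=n[u]/\rho$ is continuous and positive. For $v\ne w_t$, we have
\begin{equation}\label{k}
\begin{gathered}
DV(t;u,v)[e]=\int_0^tk(t,\tau,v)e(\tau)\dd\tau,\\
k(t,\tau,v)=3\bar R(\tau)\exp\Big(\int_\tau^tu\bar R^{-2}\Big)\one_{v>w_t}.
\end{gathered}
\end{equation}
As a function of $v$, $k$ is a product of bounded monotone functions.

\begin{lemma}\label{lemTaylor}
If $\|e\|+\|e'\|\le\varepsilon\le1$, then
\begin{multline*}
\big|\psi(V(t;u+e+e',v))-\psi(V(t;u+e,v))-\psi'(\bar V)DV(t;u,v)[e']\big|\\
\lesssim\|e'\|\Big(\one_{|v-w_t|\le C\varepsilon}+\varepsilon|v-w_t|^{-2/3}\Big).
\end{multline*}
\end{lemma}

\begin{proof}
For $|v-w_t|\le C\varepsilon$ we use Lemma \ref{lemW} i). For $v<w_t-C\varepsilon$, with $C$ large, all the volumes vanish. For $v>w_t+C\varepsilon$ and $\|a-u\|\le\varepsilon$, we have $V(\tau;a,v)\asymp v-w_t+t-\tau$. The first variation of $V$ is bounded. The second variation solves a linear equation with the integrable coefficient $aV^{-2/3}$ and a source $O(V^{-5/3})$, so it is $O(|v-w_t|^{-2/3})$. Taylor's formula concludes the proof.
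\end{proof}

\begin{lemma}\label{lemM}
\begin{enumerate}
\item[i)] If $\varphi$ is holomorphic near $[\min\lambda^2,\max\lambda^2]$, then $\varphi(\M)$ is the multiplication by $\varphi(\lambda^2)$ plus a Volterra operator with bounded kernel. The function $\G(x)=e^{-|x|\sqrt\M}\Phi(x)$ is a fundamental solution of $-\Delta+\M$, and $\|\nabla^m\G(x)\|\lesssim e^{-c|x|}|x|^{-1-m}$ for $m=0,1$.
\item[ii)] Let $e\in\X$, $\alpha(t)=\int_0^te$, and let $\Psi^{\rm id}_t$ correspond to $\psi={\rm id}$. Then
$$
|D\Psi_t[u]e|\lesssim|\alpha(t)|+\int_0^t|\alpha|,\qquad|\alpha(t)|\lesssim|D\Psi^{\rm id}_t[u]e|+\int_0^t|\alpha| .
$$
\item[iii)] There is $u_1\in\X$, unique almost everywhere, such that $\nu^1_t({\rm id})=0$ on $[0,T]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lemW}, $\M e(t)=\lambda(t)^2e(t)+\int_0^tm(t,\tau)e(\tau)\dd\tau$ with $m$ bounded. For $z$ outside the range of $\lambda^2$, the Volterra series for $(z-\M)^{-1}$ converges and has the same form. We obtain i) from Cauchy's formula, on a contour contained in $\{\operatorname{Re}z>0\}$.

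The equation for $\bar R$ gives $\partial_\tau k=-3\bar R(\tau)^{-2}\exp(\int_\tau^tu\bar R^{-2})$ for $v>w_t$. Integrating by parts,
\begin{equation}\label{ipp}
DV(t;u,v)[e]=3\bar R(t)\alpha(t)+O\Big(\one_{v>w_t}\int_0^t\bar R^{-2}|\alpha|\Big).
\end{equation}
We integrate in $v$ and use \eqref{R-2} and $\rho\gtrsim1$. This proves ii).

Finally, $\Psi_t^{\rm id}[a]=\int vf_0\dd v+3\int_0^tJ[a]$. Therefore
$$
\nu^1_t({\rm id})=\frac3{4\pi}\int_0^t\M u_1+\mathcal B(t),
$$
where $\mathcal B$ does not involve $u_1$ and $\mathcal B(0)=0$. As $\M$ is invertible, it suffices to check that $\mathcal B$ is Lipschitz. This is clear for the part containing $D^2\Psi_t^{\rm id}=3\int_0^tD^2J$. In the other part, $DV(t;u,v)[\sqrt\M\bar q_v]$ is bounded, has a time derivative $O(\bar R^{-2})$ before extinction, and then jumps to $0$. We conclude by \eqref{R-2}, since $w_t$ is Lipschitz and $f_0$ is bounded.
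\end{proof}

\subsection{A droplet in a slowly varying field}\label{onedrop}

We consider one droplet \eqref{param} and omit its index. We have $\Delta U=\sum_j\mu_j$, where $\mu_j=[\partial_nU]\dd S$ is carried by the boundary of droplet $j$. For our droplet, we write $\mu$ as the image of $N^{-1}\sigma\dd\omega$ under \eqref{param}. The function $U+\Phi*\mu$ is harmonic near the droplet. We call it $A(y)$ in the variable $y=N(x-x_i)$. Define
$$
\Sg_g\sigma(\omega)=\int_{\mathbb S}\Phi\big(X_g(\omega)-X_g(\omega')\big)\sigma(\omega')\dd\omega',\qquad\mathbf n_g=r_g^2\omega-r_g\nabla r_g,
$$
and let $\kappa_g$ be the curvature of $X_g(\mathbb S)$. The last two equations of \eqref{MS} read
\begin{gather}
\Sg_g\sigma=R\,A(\xi+RX_g)-\kappa_g,\label{GT}\\
R^3\partial_tg+q(1+3g)+\beta\cdot\mathbf n_g=\sigma,\qquad q=R^2\dot R,\quad\beta=R^2\dot\xi.\label{kin}
\end{gather}
We have $\int\mathbf n_g=0$ and $\|\mathbf n_g-\omega\|_2\lesssim\|g\|_3$. Projecting \eqref{kin} on the degrees $0$ and $1$, we find that $q=\oint\sigma$ and that $\beta$ solves $\int\omega(\beta\cdot\mathbf n_g)=\int\omega\sigma$.

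Fix $A_*,R_*\ge1$ and $K=1+2R_*$. We assume that $R\le R_*$, $|\xi|\le1$, that $\|g\|_3$ is small, and that $A$ is harmonic near the closed ball $B_K$. We set
$$
b=RA(0)-1,\qquad f=R\big(A(\xi+RX_g)-A(0)\big),\qquad\vartheta=\|A-A(0)\|_{C^4(B_K)} .
$$
Then $\|f\|_3\lesssim R\vartheta$, and \eqref{GT} becomes
\begin{equation}\label{sigma}
\sigma=b\,\Sg_g^{-1}1+\Sg_g^{-1}f-\Sg_g^{-1}(\kappa_g-1).
\end{equation}
By Lemma \ref{lemS},
\begin{equation}\label{low}
\|\sigma-b\|_0+|q-b|+|\beta|\lesssim(1+|b|)\|g\|_3+R\vartheta .
\end{equation}

\begin{lemma}\label{lemShape}
There is $\varepsilon_*>0$, depending on $A_*$ and $R_*$, with the following property. Suppose that $g(0)=0$ and $\xi(0)=0$, and that on $[0,t_0)\subset[0,T]$ we have
$$
0<R\le R_*,\quad|\xi|\le1,\quad\|g\|_3\le\varepsilon_*,\quad|A(0)|\le A_*,\quad\vartheta\le\vartheta_*\le\varepsilon_* .
$$
Then, on this interval,
$$
\|g\|_3\lesssim R\vartheta_*,\qquad|\xi|\lesssim\vartheta_*,\qquad|q-b|\lesssim R\vartheta_*^2 .
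$$
Moreover $R$ and $\xi$ have limits at $t_0$. If the limit of $R$ is positive, then $g$ has a limit in $H^3$.
\end{lemma}

\begin{proof}
Let $\Lambda_l=(2l+1)(l-1)(l+2)/2$, so that $\Lambda_l\ge(1+l)^3/3$ for $l\ge2$. We insert \eqref{sigma} in \eqref{kin} and apply Lemma \ref{lemS} and \eqref{low}. For $l\ge2$, this gives
$$
R^3\partial_tg_l=-\big(\Lambda_l-b(l-2)\big)g_l+\mathcal R_l,\qquad\|\mathcal R\|_{3/2}\lesssim\|g\|_3\|g\|_{9/2}+R\vartheta_* .
$$
For $\varepsilon_*$ small, we have $|q-b|\le1/4$ and
$$
\Lambda_l-b(l-2)+q\ge\tfrac14(1+l)^3-CR^3 .
$$
Indeed, if $R\le1/(2A_*)$, then $-3/2\le b\le-1/2$ and the inequality holds with $C=0$. Otherwise $R$ is bounded below and $b$ is bounded. Hence $p=\|g\|_3^2/R^2$ satisfies, by Young's inequality,
\begin{equation}\label{energy}
R^3\dot p+c\,R^{-2}\|g\|^2_{9/2}\le CR^3p+C\vartheta_*^2 .
\end{equation}
It follows that $\dot p\le Cp$ whenever $p\ge C\vartheta_*^2/c$. Thus $p\lesssim\vartheta_*^2$.

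Once $R\le1/(2A_*)$, we have $R^2\dot R\le-1/4$. Therefore $\int R^{-2}\dd t\lesssim1$, and \eqref{low} gives $\int|\dot\xi|\dd t\lesssim\vartheta_*$.

Next we take the mean of \eqref{sigma}. The terms which are linear in $g$ have mean zero, so that
$$
q-b=\oint f+O(\|g\|_3^2+R\vartheta_*\|g\|_3).
$$
By the mean value property, $\oint f=R(A(\xi)-A(0))+O(R\vartheta_*\|g\|_3)=O(R\vartheta_*^2)$. This is the third estimate.

Finally, $R^3$ is Lipschitz in time. If $R$ stays away from zero, then \eqref{energy} gives $g\in L^2_tH^{9/2}$ up to $t_0$. The equation gives $\partial_tg\in L^2_tH^{3/2}$, so $g$ is continuous in $H^3$ up to $t_0$.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{proofs}

Throughout this section we set
$$
\eta=N^{-49/100},\qquad\delta=N^{-1/16}\eta,\qquad A_*=\|u\|+2,\qquad R_*^2=R_0^2+2A_*T+1 .
$$
Since $s\asymp N^{-1/8}$, we have
\begin{equation}\label{exponents}
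N^{-3/5}+s^{1/2}\eta+s^2\eta^{2/3}\lesssim\delta\le N^{-11/20},\qquad N^{-17/16}\le\eta\delta\le N^{-1-1/25}.
\end{equation}
Let $\chi\ge0$ be a smooth radial mollifier at the scale $\ell$, supported in $B(0,\ell)$. We write $\chi_j=\chi(\cdot-x_j)$ and $\tU=\chi*U$. The $\chi_j$ have disjoint supports, and $\chi_j/N\lesssim1$. For an extinct droplet we set $R_j=q_j=0$, and we write $\one_j=\one_{R_j>0}$.

\subsection{Extraction of the point charges}

\begin{prop}\label{propCharges}
Suppose that, at some time, all living droplets satisfy
\begin{equation}\label{geom}
R_j\le R_*,\qquad|\xi_j|\le1,\qquad\|g_j\|_3\le N^{-3/5}.
\end{equation}
Let $B=1+\|\tU\|_\infty$ and $c_N=4\pi N^{-1}(\chi*\Phi)(0)\asymp N^{-2/3}$. For each living droplet $i$, with the notation of Section \ref{onedrop},
\begin{equation}\label{ambient}
\vartheta\lesssim N^{-2/3}B,\qquad|q_i|\lesssim B,\qquad A(0)=\tU(x_i)+c_Nq_i+O(N^{-2}B).
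\end{equation}
Moreover, for all $j$ and uniformly in space,
\begin{equation}\label{monopole}
q_j=R_j\tU(x_j)-\one_j+O(N^{-3/5}B),\qquad\Delta\tU=\frac{4\pi}N\sum_jq_j\chi_j+O(N^{-2/3}B).
\end{equation}
\end{prop}

\begin{proof}
The function $A_i=U+\Phi*\mu_i$ is harmonic in $B(x_i,3\ell)$. By the mean value property,
$$
A_i=\tU+(\chi*\Phi)*\mu_i\quad\text{on }B(x_i,2\ell).
$$
Let $m_i$ be the supremum of $|A_i|$ on this ball. We obtain $m_i\le B+CN^{-2/3}\|\sigma_i\|_0$. Interior estimates give $\vartheta\lesssim m_i/(N\ell)$, and then \eqref{low} gives $\|\sigma_i\|_0\lesssim1+m_i$. Hence $m_i+\|\sigma_i\|_0\lesssim B$.

The measure $\mu_i$ has mass $4\pi q_i/N$ and total variation $O(B/N)$, and it is supported in $B(x_i,K/N)$. We have $|\chi*\Phi(x)-\chi*\Phi(0)|\lesssim\ell^{-3}|x|^2$, which completes \eqref{ambient}. The first part of \eqref{monopole} follows from \eqref{low}. The second follows from $\Delta\tU=\sum\chi*\mu_j$ and $|\nabla\chi|\lesssim\ell^{-4}$.
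\end{proof}

\subsection{Estimates on random sums and on the screened operator}

We call a function $h$ on $[0,R_0^3]$ \emph{admissible} if it is left-continuous, has total variation $O(1)$, and satisfies $\int hf_0=0$. For such a function, we consider the periodic solution of
\begin{equation}\label{Zh}
(1-\Delta)Z_h=\frac1N\sum_jh(v_j^0)\chi_j .
\end{equation}

\begin{prop}\label{propEvent}
There is an event $\mathcal O$, of probability at least $1-\exp(-N^{1/200})$, on which the following holds. For every admissible $h$,
\begin{equation}\label{G1}
\|Z_h\|_\infty\lesssim\eta,\qquad|Z_h(x)-Z_h(x')|\lesssim\delta\quad\text{if }|x-x'|\le4s .
\end{equation}
For every cube $Q$ and every interval $I$,
\begin{equation}\label{G2}
\Big|\frac1{n_Q}\#\{j:\ x_j\in Q,\ v_j^0\in I\}-\int_If_0\Big|\lesssim\delta+s^{1/2}|I| .
\end{equation}
\end{prop}

\begin{proof}
We have $h(v)=\int(\one_{v>y}-P(y))\dd h(y)$. So it suffices to prove \eqref{G1} for $h(v)=\one_{v>y}-P(y)$, uniformly in $y$. We have $Z_h(x)=\sum_{j=1}^Mc_j(x)h(v_j^0)$, where $Nc_j$ is the periodization of $Y_1*\chi_j$. By \eqref{H1}, for $|x-x'|\le5s$,
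$$
\sum_j(|c_j|+|\nabla c_j|)\lesssim1,\qquad\sum_jc_j^2\lesssim\frac1N,\qquad\sum_j|c_j(x)-c_j(x')|^2\lesssim\frac sN .
$$
For fixed $x,x',y$, Hoeffding's inequality gives \eqref{G1} outside an event of probability $C\exp(-cN^{1/50})$. It gives the same for the sums restricted to the weights of one sign. We apply this on grids of mesh $1/N$. We pass to all $x,x'$ by the Lipschitz bound, and to all $y$ by monotonicity.

For a fixed interval of length at most $2\eta$, Bernstein's inequality bounds the left side of \eqref{G2} by $\delta$, outside an event of probability
$$
2\exp(-cn_Q\delta^2/\eta)\le2\exp(-c'N^{1/100}).
$$
We apply this to the intervals with endpoints on the grid. Other short intervals are treated by monotonicity, and long ones are cut into pieces of length $\eta$. In total we have excluded at most $L^3N^C$ events, and $L\le\exp(N^{1/200})$.
\end{proof}

From now on we work on $\mathcal O$. We introduce the linear approximation of $\tU-u$:
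$$
E^1=-\frac{4\pi}N\sum_j(\G*\chi_j)\bar q_j,\qquad\text{so that}\qquad(-\Delta+\M)E^1=-\frac{4\pi}N\sum_j\bar q_j\chi_j .
$$
For each $t$, the function $v\mapsto\bar q_v(t)$ is admissible. If $Z(t,\cdot)$ is the associated field \eqref{Zh}, then $E^1=-4\pi(Z+\G*(1-\M)Z)$. Consequently, for some constant $C_1$,
\begin{equation}\label{E1}
\|E^1(\cdot,x)\|\le C_1\eta,\qquad\|E^1(\cdot,x)-E^1(\cdot,x')\|\lesssim\delta\quad\text{if }|x-x'|\le4s .
\end{equation}

We say that a periodic function $h$ on $\R^3$ is \emph{of type} $(\alpha,\beta,\gamma)$ if it has a periodic decomposition $h=\sum_Qh_Q$, where $h_Q$ is supported in the doubled cube $2Q$ and
$$
\Big|\int h_Q\Big|\lesssim\alpha s^3,\qquad\int|h_Q|\lesssim\beta s^3,\qquad|h_Q|\lesssim\gamma .
$$
When $h$ contains a sum over the $\chi_j$, we assign $\chi_j$ to the cube which contains $x_j$. The following lemma tests such a function against the two solutions of screened problems that we need.

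\begin{lemma}\label{lemDual}
Let $h$ be of type $(\alpha,\beta,\gamma)$ and let $h'$ be admissible. Then
$$
\|Y_{\lambda(t)}*h\|_\infty\lesssim\alpha+s\beta+s^2\beta^{2/3}\gamma^{1/3},\qquad\frac1{L^3}\Big|\int_{\mathbb T}Z_{h'}\,h\Big|\lesssim\eta\alpha+\delta\beta .
$$
\end{lemma}

\begin{proof}
On each cube $2Q$, we replace the test function by its value at the centre $x_Q$. With \eqref{G1}, this gives the second bound. In the first one, the cubes at distance larger than $4s$ from the pole contribute $O(\alpha+s\beta)$, because $Y_\lambda$ and $\nabla Y_\lambda$ are integrable. Each of the boundedly many other cubes contributes $O(\gamma r^2+\beta s^3/r)$ for any $r>0$. We choose $r^3=\beta s^3/\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

We set
$$
F=\tU-u-E^1,\qquad d(t)=\|F(t,\cdot)\|_\infty .
$$
For a living droplet we define $a_j=(1+q_j)/R_j$, and after extinction we define $a_j=\tU(x_j)$. Thus $v_j(t)=V(t;a_j,v_j^0)$ holds exactly.

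Let $t^*$ be the largest time in $[0,T]$ such that the solution exists on $[0,t^*)$ and satisfies there both \eqref{geom} and $\|\tU-u\|_\infty\le2C_1\eta$. We allow $t^*=0$ for the moment. By Proposition \ref{propCharges}, Lemma \ref{lemShape} applies on $[0,t^*)$ with $\vartheta_*=CN^{-2/3}$. It yields
\begin{equation}\label{aj}
|\xi_j|+\|g_j\|_3\lesssim N^{-2/3},\qquad a_j=\tU(x_j)+c_Nq_j+O(N^{-4/3}),\qquad|q_j|\lesssim1 .
\end{equation}
In particular $|a_j|\le A_*$, and so $R_j^2\le R_*^2-1$. The configuration has a limit at $t^*$, from which we remove the droplets of radius zero. Some droplets remain, since $\sum_jq_j=0$ by periodicity and the volume is conserved. This configuration defines $U(t^*)$, and it satisfies \eqref{geom} with strict inequalities.

\begin{prop}\label{propF}
For $t\le t^*$, we have $d(t)\lesssim\delta$, and $\Delta F(t,\cdot)$ is of type $(\delta,\eta,1)$. Moreover,
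\begin{equation}\label{local}
\frac1M\sum_{i=1}^M\Big(|q_i-\bar q_i|+\sup_{B(x_i,\ell)}|\Delta F|\Big)\lesssim\eta .
\end{equation}
\end{prop}

\begin{proof}
Fix $t\le t^*$ and let $H=\delta+\int_0^td$. By the definition of $t^*$, we have $H\lesssim\eta$. We do not assume any bound on $d=d(t)$. Let $\bar R_j=\bar R(t,v_j^0)$ and $\bar\one_j=\one_{\bar R_j>0}$, and set
$$
p_j=u(R_j-\bar R_j)-(\one_j-\bar\one_j)+R_jE^1(x_j).
$$
By \eqref{monopole} and the equation for $E^1$,
\begin{equation}\label{eqF}
(-\Delta+\lambda^2)F=h_1+h_2+h_3,
\end{equation}
where $|h_3|\lesssim N^{-3/5}(1+d)$ and
$$
h_1=4\pi\Big(\rho F-\frac1N\sum_jR_jF(x_j)\chi_j\Big),\qquad h_2=\M E^1-\frac{4\pi}N\sum_jp_j\chi_j .
$$

We first show that $h_2$ is of type $(H,\eta,1)$. Fix a cube $Q$ and write $\langle\cdot\rangle_Q$ for the average over its $n_Q$ centres. Let $a^Q=u+E^1(\cdot,x_Q)$. For $x_j\in Q$, \eqref{E1} and \eqref{aj} give $\int_0^t|a_j-a^Q|\lesssim H$. By Lemma \ref{lemW} i), for every $y\in[0,R_*^3]$,
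$$
\one_{v_j^0>W(t;a^Q,y)+CH}\le\one_{v_j(t)>y}\le\one_{v_j^0>W(t;a^Q,y)-CH}.
$$
Both thresholds lie within $O(\eta)$ of $W(t;u,y)$. Therefore \eqref{G2} gives
\begin{align*}
\big\langle\one_{v_j(t)>y}-\one_{\bar R_j^3>y}\big\rangle_Q&=P(W(t;a^Q,y))-P(W(t;u,y))+O(H),\\
\big\langle|\one_{v_j(t)>y}-\one_{\bar R_j^3>y}|\big\rangle_Q&\lesssim\eta,\\
\big\langle\one_{v_j(t)>y}\big\rangle_Q&=P(W(t;u,y))+O(s^{1/2}).
\end{align*}
We use these relations with $y=0$, and with $y=r^3$ integrated in $r$. We obtain
\begin{equation}\label{cube}
\langle R_j\rangle_Q=\rho+O(s^{1/2}),\qquad\langle|p_j|\rangle_Q\lesssim\eta,
\end{equation}
and, by Lemma \ref{lemW} iii),
\begin{align*}
\langle p_j\rangle_Q&=u\big(\rho[a^Q]-\rho\big)-\big(n[a^Q]-n[u]\big)+\rho E^1(x_Q)+O(H)\\
&=\frac1{4\pi}\M E^1(x_Q)+O(H).
\end{align*}
With \eqref{H2} and \eqref{E1}, this proves the claim on $h_2$. Lemma \ref{lemDual} and \eqref{exponents} then give $\|Y_\lambda*h_2\|_\infty\lesssim H$.

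We turn to $h_1$. Since $|h_1|\lesssim d$, the function $Y_\lambda*h_1$ is Lipschitz with constant $O(d)$. As $F=Y_\lambda*(h_1+h_2+h_3)$, the oscillation of $F$ on a cube is $O(sd+H)$. By \eqref{cube} and \eqref{H2}, $h_1$ is thus of type $(s^{1/2}d+H,d,d)$. Lemma \ref{lemDual} yields $d\lesssim s^{1/2}d+H$, that is,
$$
d(t)\lesssim\delta+\int_0^td .
$$
Gronwall's lemma gives $d\lesssim\delta$.

Now $F$, $h_1$ and $h_3$ are $O(\delta)$ and $H\lesssim\delta$, so \eqref{eqF} gives the type of $\Delta F$. On $B(x_i,\ell)$ we have $|\Delta F|\lesssim|p_i|+\eta$. Also $q_i-\bar q_i=p_i+O(\delta)$ by \eqref{monopole}. Hence \eqref{local} follows from \eqref{cube}.
\end{proof}

In particular $\|\tU-u\|_\infty\le C_1\eta+C\delta<2C_1\eta$ at time $t^*$. If $t^*<T$, Lemma \ref{lemLocal} continues the solution beyond $t^*$. All the inequalities defining $t^*$ then persist for a short time, which is a contradiction. So $t^*=T$. Uniqueness also follows from Lemma \ref{lemLocal}.

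It remains to relate $a_i$ to $e_i$. The mean value formula for $-\Delta+\M$ gives $\G*\chi=(I+O(\ell^2))\G$ outside $B(0,\ell)$, with a factor that does not depend on the point. At the origin, we expand the exponential and find
$$
\frac{4\pi}N(\G*\chi)(0)=c_N-\frac1N\sqrt\M+O(N^{-4/3}).
$$
The periodic images of $x_i$ contribute $O(e^{-cL})$. Hence
$$
E^1(x_i)=(I+O(\ell^2))e_i-c_N\bar q_i+\frac1N\sqrt\M\,\bar q_i+O(N^{-4/3}).
$$
By \eqref{E1}, this implies $\|e_i\|\lesssim\eta$. With \eqref{aj}, it also gives
\begin{equation}\label{ai}
a_i-u-e_i=\frac1N\sqrt\M\,\bar q_i+F(x_i)+c_N(q_i-\bar q_i)+O(\eta\delta).
\end{equation}
The right side is $O(\delta)$. This proves Theorem \ref{thm1}.

\subsection{Proof of Theorem \ref{thm2}}

We write $O_1(\varepsilon)$ for a random variable $X$ such that $\E[\one_{\mathcal O}|X|]\lesssim\varepsilon$, uniformly in $t$. In this part, sums over $i$ run from $1$ to $M$. We recall that $M\asymp NL^3\ge N^{5/2}$.

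We apply Lemma \ref{lemTaylor} with $e=e_i$, $e'=a_i-u-e_i$ and $\varepsilon=C\eta$. Since $f_0$ is bounded, the remainder is $O_1(\eta\delta)$. We then insert \eqref{ai}. By \eqref{local}, the term $c_N(q_i-\bar q_i)$ contributes $O(N^{-2/3}\eta)$. We obtain
\begin{equation}\label{split}
\frac1M\sum_i\psi(v_i(t))=S+\frac1M\sum_i\psi'(\bar V_i)\,DV(t;u,v_i^0)[F(\cdot,x_i)]+O_1(\eta\delta),
\end{equation}
where $\bar V_i=V(t;u,v_i^0)$ and
$$
S=\frac1M\sum_i\Big(\psi\big(V(t;u+e_i,v_i^0)\big)+\frac1N\psi'(\bar V_i)\,DV(t;u,v_i^0)[\sqrt\M\,\bar q_i]\Big).
$$

We only know that $F=O(\delta)$, which is much larger than $1/N$. The next proposition shows that the correlation between $F(\cdot,x_i)$ and $v_i^0$ is nevertheless negligible.

\begin{prop}\label{propKey}
Let $\bar F=M^{-1}\sum_iF(\cdot,x_i)$. On $\mathcal O$,
$$
\frac1M\sum_i\psi'(\bar V_i)\,DV(t;u,v_i^0)[F(\cdot,x_i)]=D\Psi_t[u]\bar F+O(\eta\delta).
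$$
\end{prop}

\begin{proof}
Fix $\tau\le t$. Let $h$ be the function $v\mapsto\psi'(\bar V(t,v))k(t,\tau,v)$ minus its mean with respect to $f_0$. It is admissible by \eqref{k}. It suffices to show that, at time $\tau$,
$$
\frac1M\sum_ih(v_i^0)F(x_i)=O(\eta\delta).
$$
We have $|F(x_i)-\int\chi_iF|\lesssim\ell^2\sup_{B(x_i,\ell)}|\Delta F|$. By \eqref{local}, we may therefore replace $F(x_i)$ by $\int\chi_iF$, at the cost $O(\ell^2\eta)$. Now \eqref{Zh} gives
$$
\frac1M\sum_ih(v_i^0)\int\chi_iF=\frac NM\int_{\mathbb T}Z_h\,(1-\Delta)F .
$$
By Proposition \ref{propF}, $(1-\Delta)F$ is of type $(\delta,\eta,1)$. The second estimate of Lemma \ref{lemDual} concludes the proof.
\end{proof}

The quantity $S$ is an explicit function of the initial volumes. We denote by $\mathcal B_t(\psi)$ the right side of \eqref{nu1} with $u_1$ replaced by $0$.

\begin{prop}\label{propS}
We have $S=\Psi_t[u]+N^{-1}\mathcal B_t(\psi)+O_1(\eta\delta)$.
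\end{prop}

\begin{proof}
Here we work on the whole probability space, on which $\|e_i\|\lesssim1$ by \eqref{H1}. Changing one variable $v_j^0$ changes the $e_i$ by amounts whose sum over $i$ is $O(1)$. By Lemma \ref{lemW} i), it changes $S$ by $O(1/M)$. The Efron--Stein inequality gives $\operatorname{Var}S\lesssim1/M\lesssim N^{-5/2}$. So it remains to compute $\E S$.

The second term of $S$ gives exactly the first term of $N^{-1}\mathcal B_t(\psi)$. The field $e_i$ is independent of $v_i^0$ and centred. Moreover $\E\|e_i\|^3\lesssim\eta^3$, by the bound on $\mathcal O$ and the size of its complement. Lemma \ref{lemW} iii) therefore gives
$$
\E\,\psi\big(V(t;u+e_i,v_i^0)\big)=\E\,\Psi_t[u+e_i]=\Psi_t[u]+\tfrac12\E\,D^2\Psi_t[u](e_i,e_i)+O(\eta^3).
$$
The $\bar q_j$ are independent and centred. Hence
$$
\E\,D^2\Psi_t[u](e_i,e_i)=\frac1{N^2}\sum_{j\not\equiv i}\Xi(x_i-x_j)+O(e^{-cL}),
$$
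where the error comes from periodic images and
$$
\Xi(x)=\frac1{|x|^2}\int D^2\Psi_t[u](z_{|x|,v},z_{|x|,v})f_0\dd v .
$$
We have $|\nabla^m\Xi|\lesssim e^{-c|x|}|x|^{-2-m}$ for $m=0,1$. We compare $N^{-1}\sum_j\Xi(x_i-x_j)$ with $\int\Xi$ cube by cube. By \eqref{H1}, the cubes within $4s$ of $x_i$ contribute $O(s)$ to each. By \eqref{H2}, the other cubes give an error $O(s^{1/2}+s|\log s|)$. Finally, $\frac12\int_{\R^3}\Xi$ is the last term of \eqref{nu1}, and $s^{1/2}/N\le\eta\delta$.
\end{proof}

We now complete the proof. By definition, $\nu_t^1(\psi)=\mathcal B_t(\psi)+D\Psi_t[u]u_1$. So \eqref{split} and the last two propositions give
\begin{equation}\label{last}
\frac1M\sum_i\psi(v_i(t))=\Psi_t[u]+\frac1N\nu^1_t(\psi)+D\Psi_t[u]\Big(\bar F-\frac{u_1}N\Big)+O_1(\eta\delta).
\end{equation}
We identify $\bar F$ through the conservation of volume. Take $\psi={\rm id}$. The left side of \eqref{last} is then
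$$
\frac1M\sum_iv_i^0=\Psi^{\rm id}_t[u]+O_1(M^{-1/2}),
$$
and $\nu^1_t({\rm id})=0$. Hence $D\Psi^{\rm id}_t[u](\bar F-u_1/N)=O_1(\eta\delta)$.

Let $\alpha(t)=\int_0^t(\bar F-u_1/N)$. The second inequality of Lemma \ref{lemM} ii) and Gronwall's lemma give $\E[\one_{\mathcal O}|\alpha(t)|]\lesssim\eta\delta$. The first inequality then shows that the third term on the right side of \eqref{last} is $O_1(\eta\delta)$ for every $\psi$. By \eqref{exponents}, Theorem \ref{thm2} is proved.

\section{Final remarks}\label{final}

In our units, the growth law of Marqusee and Ross reads, to first order,
$$
R^2\dot R=(\hat uR-1)\Big(1+\frac{\lambda R}N\Big),
$$
where $\hat u$ is fixed by the conservation of volume. Writing $\hat u=u+u_1^{\rm MR}/N$, the corresponding correction is
$$
\nu^{\rm MR}_t(\psi)=\int\psi'(\bar V)\,DV(t;u,v)\big[u_1^{\rm MR}+\lambda\bar q_v\big]f_0\dd v,\qquad\nu_t^{\rm MR}({\rm id})=0 .
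$$
The next statement shows that the correction \eqref{nu1} initially speeds up the decay of the surface area, and that it differs from $\nu^{\rm MR}$.

\begin{prop}
Assume that $f_0$ vanishes near $0$. Let $R=v^{1/3}$, and let $\langle\cdot\rangle$ be the mean with respect to $f_0$.
\begin{enumerate}
\item[i)] If $\psi(v)=v^{2/3}$ near the support of $f_0$, then as $t\to0$,
$$
\nu^1_t(\psi)=-4\sqrt\pi\,\frac{\langle R^2\rangle-\langle R\rangle^2}{\langle R\rangle^{3/2}}\;t+O(t^2).
$$
\item[ii)] If $\psi(v)=e^{mv}$ and $m$ is large, then $\liminf_{t\to0}t^{-2}\big(\nu_t^1(\psi)-\nu_t^{\rm MR}(\psi)\big)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
For short times no droplet vanishes, so $V$ is smooth in the field. For bounded $e$, we have $DV[e]=3R\int_0^te+O(t^2)$ and $D^2V=O(t^2)$. By Lemma \ref{lemM} i), $(\sqrt\M-\lambda)\bar q_v=O(t)$. Let $\lambda_0=(4\pi\langle R\rangle)^{1/2}$ and $q_0=R/\langle R\rangle-1$ be the initial values of $\lambda$ and $\bar q_v$.

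The constraint $\nu^1_t({\rm id})=0$ gives $\langle R\rangle\int_0^tu_1=-\lambda_0\langle Rq_0\rangle t+O(t^2)$. In case i) we have $\nu_t^1(\psi)=2\int_0^tu_1+O(t^2)$, because $\langle q_0\rangle=0$. The formula follows.

For ii), we subtract the two volume constraints and use Lemma \ref{lemM} ii). This gives $\int_0^t(u_1-u_1^{\rm MR})=O(t^2)$, and so $DV[u_1-u_1^{\rm MR}]=O(t^2)$ by \eqref{ipp}. Thus all the terms of $\nu^1_t-\nu_t^{\rm MR}$ which contain $\psi'$ are bounded by $Ct^2\langle|\psi'(\bar V)|\rangle$, with $C$ independent of $\psi$. In the term which contains $\psi''$, we use $z_{r,v}(\tau)\to e^{-r\lambda_0}q_0(v)$ as $\tau\to0$. We obtain
$$
\liminf_{t\to0}\frac{\nu^1_t(\psi)-\nu_t^{\rm MR}(\psi)}{t^2}\ge\frac{9\pi\langle q_0^2\rangle}{\lambda_0}\langle R^2\psi''\rangle-C\langle|\psi'|\rangle .
$$
This is positive for $\psi=e^{mv}$ and $m$ large, since $R$ is bounded below and $\langle q_0^2\rangle>0$.
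\end{proof}

Our results have two limits. First, $T$ is arbitrary but fixed, so they do not determine the effect of the correction on the self-similar regime $t\to\infty$. Second, \eqref{H1} excludes Poisson centres, and with them the coalescence of droplets.

\appendix
\section{Layer potentials and local existence}

\begin{lemma}\label{lemS}
For $g,\tilde g$ small in $H^3(\mathbb S)$, the following holds.
\begin{enumerate}
\item[i)] The map $g\mapsto\Sg_g^{-1}$ is analytic with values in $\mathcal L(H^1,L^2)$ and in $\mathcal L(H^{5/2},H^{3/2})$. On the harmonics of degree $l$, $\Sg_0^{-1}$ is the multiplication by $2l+1$. Moreover,
$$
\Big\|\Sg_g^{-1}1-1-\sum_l(l+1)g_l\Big\|_{3/2}\lesssim\|g\|_3^2 .
$$
\item[ii)] The map $g\mapsto\kappa_g$ is analytic from $H^3$ to $H^1$. We have $\kappa_g=1-\frac12(\Delta+2)g+\mathcal K(g)$, with $\|\mathcal K(g)\|_1\lesssim\|g\|_3^2$ and
$$
\|\mathcal K(g)-\mathcal K(\tilde g)\|_{5/2}\lesssim(\|g\|_3+\|\tilde g\|_3)\|g-\tilde g\|_{9/2}+(\|g\|_{9/2}+\|\tilde g\|_{9/2})\|g-\tilde g\|_3 .
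$$
\end{enumerate}
\end{lemma}

\begin{proof}
Using a linear extension operator, we extend $X_g$ to a diffeomorphism $\Theta$ of $\R^3$ such that $\Theta-{\rm id}$ is small in $H^{7/2}$ and supported in $B_{3/2}$. The matrix
$$
\mathsf B=\det(\nabla\Theta)\,\nabla\Theta^{-1}\nabla\Theta^{-\top}
$$
is analytic in $g$, with values in $I+H^2$. The pull-back $p$ of the single layer potential solves $-\div(\mathsf B\nabla p)=\sigma\dd\omega$, and its trace on $\mathbb S$ is $\Sg_g\sigma$. Thus
$$
p=p_0+(-\Delta)^{-1}\div\big((\mathsf B-I)\nabla p\big),
$$
where $p_0$ corresponds to $g=0$.

Let $m\in\{0,2\}$, and consider the vector fields on $B_2$ which are $H^m$ on each side of $\mathbb S$. Multiplication by $H^2$ functions is bounded on this space. By the regularity of the transmission problem, so is $\nabla(-\Delta)^{-1}\div$, acting on fields supported in $B_{3/2}$. Also $\nabla p_0$ belongs to this space if $\sigma\in H^{m-1/2}$. The Neumann series shows that $\Sg_g$ is analytic in $\mathcal L(H^{m-1/2},H^{m+1/2})$. Interpolating the coefficients of the power series gives analyticity in $\mathcal L(L^2,H^1)$. Since $\Sg_0=(2l+1)^{-1}$ is an isomorphism, $\Sg_g^{-1}$ is analytic too.

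For smooth $g$, the identity
$$
|X_g(\omega)-X_g(\omega')|^2=r_g(\omega)r_g(\omega')|\omega-\omega'|^2+\big(r_g(\omega)-r_g(\omega')\big)^2
$$
shows that the linear part of $\Sg_g1$ is $-\frac12(g+\Sg_0g)$. This gives i).

For ii), let $\mathsf w=(r_g^2+|\nabla r_g|^2)^{1/2}$. Then
$$
\kappa_g=\frac1{\mathsf w}-\frac1{2r_g}\div\frac{\nabla r_g}{\mathsf w}.
$$
Hence $\mathcal K(g)=\div\mathcal K_1(g,\nabla g)+\mathcal K_0(g,\nabla g)$, where $\mathcal K_0$ and $\mathcal K_1$ are analytic and vanish to second order at the origin. The claims follow because $H^2(\mathbb S)$ is an algebra, and from the Moser estimates in $H^{7/2}\cap L^\infty$.
\end{proof}

Local existence for \eqref{MS} is classical in H\"older spaces \cite{ES}. We need it in the class used above. We call $(\xi_j,R_j,g_j)_j\in(\R^3\times(0,\infty)\times H^3)^{M'}$, with $M'\ge1$, the \emph{state} of the living droplets.

\begin{lemma}\label{lemLocal}
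From any state satisfying \eqref{geom}, problem \eqref{MS} has a unique solution for a short time. Along this solution, $\tU$ is continuous in time with values in $L^\infty$.
\end{lemma}

\begin{proof}
We write $U=c-\sum_jG*\mu_j$, with $G$ the Green function of $\mathbb T$. The unknowns $(\sigma_j)\in(L^2)^{M'}$ and $c\in\R$ are determined by \eqref{GT} and by $\sum_j\int\sigma_j=0$. This linear system is a compact perturbation of an isomorphism, by Lemma \ref{lemS}. It is injective by uniqueness for the Dirichlet problem, and hence invertible. Its coefficients and right side are locally Lipschitz in the state. The same is therefore true of $\sigma_j\in L^2$, $q_j$, $\beta_j$, $\tU\in L^\infty$, and of the ambient fields $A\in C^5(B_K)$.

Let $\Pi$ be the projection on the degrees $l\ge2$, and let $\Lambda$ be the multiplier $\Lambda_l$. For each droplet, the evolution is
$$
\dot R=R^{-2}q,\qquad\dot\xi=R^{-2}\beta,\qquad\partial_tg+R^{-3}\Lambda g=R^{-3}(\mathcal N_1+\mathcal N_2),
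$$
with
\begin{align*}
\mathcal N_1&=\Lambda g-\Pi\,\Sg_g^{-1}(\kappa_g-1),\\
\mathcal N_2&=\Pi\big(\Sg_g^{-1}(RA(\xi+RX_g)-1)-3qg-\beta\cdot\mathbf n_g\big).
\end{align*}
The term $\mathcal N_2$ is locally Lipschitz in the state, with values in $H^{3/2}$. By Lemma \ref{lemS}, $\mathcal N_1$ satisfies in $H^{3/2}$ the difference estimate stated there for $\mathcal K$.

We freeze $R$ at its initial value $R_\circ$ on the left side, and we use on $[0,t_0]$ the norm
$$
\|g\|_Z=\|g\|_{L^\infty_tH^3}+R_\circ^{-3/2}\|g\|_{L^2_tH^{9/2}} .
$$
The solution of $\partial_tg+R_\circ^{-3}\Lambda g=h$ is continuous in $H^3$ and satisfies, with a universal constant,
$$
\|g\|_Z\le C\big(\|g(0)\|_3+R_\circ^{3/2}\|h\|_{L^2_tH^{3/2}}\big).
$$
Consider a small ball centred at $(\xi(0),R_\circ,g^{\rm lin})$, where $g^{\rm lin}$ is the solution with $h=0$. On this ball, the contribution of $\mathcal N_1$ has Lipschitz constant $O(\|g\|_Z)$, which is small. We have $\|g^{\rm lin}\|_{L^2(0,t_0;H^{9/2})}\to0$ as $t_0\to0$. Hence all the other terms, including $(R_\circ^{-3}-R^{-3})\Lambda g$, have Lipschitz constants which tend to zero with $t_0$ and the radius of the ball. For the same reason, the image of the centre tends to the centre as $t_0\to0$. The contraction principle gives a solution. Any solution lies in this ball for a short time, which gives uniqueness.
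\end{proof}

\end{document}
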